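\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=2cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{qu}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cut}[1]{[\![#1]\!]}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathsf E}
\newcommand{\vv}{\mathsf v}

\title{The Chen--Yang volume conjecture holds virtually\\ for every closed hyperbolic $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
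We prove that every closed hyperbolic $3$-manifold has a finite cover whose Turaev--Viro invariants satisfy the Chen--Yang volume conjecture. If the manifold fibers over the circle, infinitely many of its cyclic covers have this property. The proof uses an exact reflection symmetry of the state sums and a minimax form of the saddle point method. Together they show that the dominant part of the quantized monodromy is concentrated at the hyperbolic holonomy, where it has bounded multiplicity.
\end{abstract}

\tableofcontents

\section{Introduction}

Quantum invariants of knots and $3$-manifolds are finite sums at roots of unity, and no metric enters their definition. Kashaev \cite{Ka} and Murakami--Murakami \cite{MM} nevertheless predicted that the colored Jones polynomials of a hyperbolic link grow at the rate of its volume. Chen and Yang \cite{CY} found the corresponding phenomenon for the Reshetikhin--Turaev and Turaev--Viro invariants at the root $e^{2\pi i/r}$.

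\begin{con}[Chen--Yang]\label{CY}
If $M$ is a hyperbolic $3$-manifold of finite volume, then, as $r$ runs over the odd integers,
$$\lim_{r\to\infty}\frac{2\pi}{r}\log \tv_r(M,e^{2\pi i/r})=\vol(M).$$
\end{con}

For closed manifolds, the conjecture was proved for fillings of the figure-eight knot by Ohtsuki \cite{Oh} and Wong--Yang \cite{WY}. Long fillings of twist knots with many twists were treated by Chen--Zhu \cite{CZ} and Ge--Meng--Wang--Yang \cite{GMWY}, and the latter paper proposes a program for long fillings of any hyperbolic link. Recently Shen \cite{Sh} and Meng--Wu--Yang--Yang \cite{MWYY} settled long integral fillings of fundamental shadow links. These proofs start from a cusped manifold with a particularly simple state sum, and deform a contour by hand. They do not apply to a manifold of large injectivity radius, or to a prescribed commensurability class. Our main result has no such restriction.

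\begin{thm}\label{main}
Every closed hyperbolic $3$-manifold has a finite cover for which Conjecture \ref{CY} is true.
\end{thm}

By Agol's virtual fibering theorem \cite{Ag}, this follows from a statement about surface bundles.

\begin{thm}\label{cyclic}
Let $\varphi$ be a pseudo-Anosov mapping class of a closed oriented surface, and let $M_n$ be the mapping torus of $\varphi^n$. There are infinitely many $n$ such that, as $r$ runs over all odd integers,
$$\lim_{r\to\infty}\frac{2\pi}{r}\log \tv_r(M_n,e^{2\pi i/r})=\vol(M_n).$$
\end{thm}

Applying Theorem \ref{main} repeatedly and using residual finiteness, we obtain the following.

\begin{cor}
Every closed hyperbolic $3$-manifold has a tower of finite covers which all satisfy Conjecture \ref{CY} and whose injectivity radii tend to infinity.
\end{cor}

As in \cite{Oh,WY,GMWY}, we turn a state sum into an integral and look for its saddle points. For a general $\varphi$ there are three new difficulties. The potential function has saddle points, also at infinity, whose values exceed the volume. No explicit contour passes through the geometric saddle point. Finally, that saddle point might occur with coefficient zero.

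Several ingredients have earlier sources. The expression of critical values by the Bloch--Wigner function is \cite[Lemma 2.2]{GMWY}. Reflections of the colors cause the cancellations found in \cite{CZ,GMWY}. For $6j$-symbols this symmetry was proposed in \cite{CM} and proved up to exponentially small errors in \cite{Sh,MWYY}; we use an exact form of it. Contours chosen by angle structures come from Teichm\"uller TQFT \cite{AK}. The convex function in our lower bound is the covolume of \cite{LY}, which is used for state integrals in \cite{LMSWY}. The volume gap rests on the barycenter method \cite{BCG}.

\medskip
\textbf{Outline of the proof.} Let $\Phi$ be the operator of $\varphi$ in the $SO(3)$ theory, so that the problem is to estimate $\tr\Phi^n$. Section \ref{s2} contains estimates in the skein algebra. Section \ref{s3} writes the state sums in a form invariant under all reflections of the colors. In Section \ref{s4} we show that, after a generic perturbation, such a sum grows exactly at the rate of a minimax critical value. In Section \ref{s5} we identify critical values with volumes, and prove that leaving the holonomy character costs a definite amount of volume.

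In Section \ref{s6} we bound $\|\Phi^n\|$ from below by a linking argument, and show that the dominant part of $\Phi^n$ is concentrated at the holonomy. Near that point the skein algebra is a Weyl algebra, and a dimension count bounds the multiplicity of its Fock module. Hence the traces of the powers of $\Phi$ cannot all cancel. Section \ref{s7} says what remains open.

\section{Preliminaries}\label{s2}

\subsection{The $SO(3)$ theory}
Put $A=e^{\pi i/r}$, $N=r/4\pi$ and $t=A^4=e^{i/N}$. Unless stated otherwise, $r\to\infty$ in a fixed odd residue class modulo $64$. Constants are independent of $r$.

Let $\Sigma$ be the fiber, of genus $g\ge2$, and put $d=3g-3$ and $\vv=\vol(M_1)$. The $SO(3)$ theory \cite{BHMV} assigns to $\Sigma$ a space $\mathcal H_r$ of dimension at most $r^d$. A pants decomposition with a dual graph gives a basis $e_j$. It is indexed by integers $0\le j_e\le (r-3)/2$ on the curves, which satisfy the triangle inequalities and have sum at most $r-2$ on each pair of pants. We put
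$$x_e=j_e+\tfrac12,\qquad \theta_e=x_e/N,\qquad \lambda_e=t^{x_e}=e^{i\theta_e}.$$
The curve $\gamma_e$ acts on $e_j$ by $-\lambda_e-\lambda_e^{-1}$. Write $\Sigma$ as the double of a planar surface cut into hexagons by arcs, and let $P_*$ consist of the doubled arcs. We use the norm for which the basis of $P_*$ is orthonormal. By \cite{Ro} and \cite[Theorem 2.9]{DKY}, there is $c_n>0$ with
\begin{equation}\label{tv}
\tv_r(M_n,e^{2\pi i/r})=c_n|\tr\Phi^n|^2.
\end{equation}

\subsection{The skein algebra}
Let $\mathcal A$ be the subalgebra of the Kauffman bracket skein algebra of $\Sigma$ spanned by the multicurves that vanish in $H_1(\Sigma;\Z/2)$. It acts on $\mathcal H_r$, and conjugation by $\Phi$ induces the action of $\varphi$. At $A=1$ it is the coordinate ring of the quotient $X$ of the $SL_2(\C)$ character variety by the sign changes $H^1(\Sigma;\Z/2)$ \cite{PS}.

The limit of $N[\,\cdot\,,Y]$ is a constant multiple $\mathsf H_Y$ of Goldman's Hamiltonian field \cite{Go}. We call $Y\in\mathcal A$ \emph{diagonal} if it is a polynomial in disjoint curves. Its flow then consists of twists, and is complete. We use the following leading term formulas \cite{FKL,Le,BD}.

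\begin{enumerate}[(S1)]
\item The algebra $\mathcal A$ is generated by multicurves $b_1,\dots,b_p$, with degrees $d_i\ge1$, such that $b_ib_j-A^{a_{ij}}b_jb_i$ is $A-1$ times a combination of words of degree less than $d_i+d_j$. (Puncture $\Sigma$ and filter by intersection with an ideal triangulation.) The same relations hold for $y_i=b_i-c_i$ with $c_i\in\C$. \emph{Words} will be words in such letters $y_i$.
\item Let a multicurve $b$ meet a pants curve $\gamma$ in $I>0$ points. Modulo terms of smaller intersection, $\gamma b=A^Ib^++A^{-I}b^-$ and $b\gamma=A^{-I}b^++A^Ib^-$, where $b^\pm$ differ from $b$ by one unit of twist.
\item Let $a$ satisfy the triangle inequalities for $P_*$, and let $m_a$ be the multicurve in the planar half with intersection numbers $2a_e$. Modulo terms of smaller intersection, $m_am_{a'}$ is a power of $A$ times $m_{a+a'}$. If $a$ is admissible, $m_ae_0$ has leading term $e_a$.
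\end{enumerate}

\begin{lem}\label{apriori}
Fix a cobordism. There is $C_0$ such that, for every link $L$ in it, the operator of the cobordism with a $k$-strand cable of $L$ has norm at most $e^{C_0N}C_L^k$. A word of length $k$ has norm at most $e^{C(N+k)}$ on $\mathcal H_r$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{apriori}]
By the surgery formula, a matrix entry is a sum of $r^{O(1)}$ Kauffman brackets with coefficients $e^{O(N)}$. Evaluate them in the two-dimensional representation. Cups and caps have norm $\sqrt2$, and a crossing has norm $1+O(1/N)$. A Jones--Wenzl projector has norm $e^{O(N)}$, because its norm is a ratio of an ordinary and a quantum binomial coefficient. The fixed part of the diagram has $O(N^2)$ crossings and $O(N)$ extrema. The cable or the word adds $O(kN+k^2)$ crossings and $O(k)$ extrema. This settles $k\le N$. For larger $k$, expand the cable in colors, or cut the word into pieces of length at most $N$.
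\end{proof}

Let $Y$ be diagonal. By (S2), the multicurves with bounded intersection numbers span a finitely generated right module over the polynomials in the pants curves. The operator $(A-1)^{-1}[\,\cdot\,,Y]$ is an endomorphism of this module. Hence, for a letter $y$,
\begin{equation}\label{comm}
yY^k=\sum_l\binom kl N^{-l}\,Y^{k-l}y^{(l)},
\end{equation}
where $y^{(l)}$ is a combination of words of length at most $C(l+1)$, with total coefficient at most $C^{l+1}$, and tends to $\mathsf H_Y^ly$. There is a similar formula for $Y^ky$.

A \emph{slot} is a pair $(Y,\kappa)$, with $Y$ diagonal and $\kappa>0$. The \emph{weight} of $Y^k$ is
\begin{equation}\label{weight}
W_\kappa(k)=\sup_{y\in\C}|y|^ke^{-N\kappa|y|^2}=\Big(\frac{k}{2e\kappa N}\Big)^{k/2}.
\end{equation}
We have $W_\kappa(k+1)/W_\kappa(k)\le((k+1)/2\kappa N)^{1/2}$, $W_\kappa(k-l)/W_\kappa(k)\le(2e\kappa N/k)^{l/2}$ and $C^k/W_\kappa(k)\le e^{C^2\kappa N}$. For a list of slots, $Y^k$ and $W(k)$ denote the ordered product and the product of the weights. The weight of a linear combination is the sum of the weights, multiplied by the moduli of the coefficients.

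Consider the slots $(y_i,R^{-2d_i})$, and let $0<\rho\le1$. A \emph{configuration} is an ordered monomial $y^k$ with further letters, called \emph{loose}, inserted anywhere. Its weight is $W(k)$ times a factor $\rho(4R)^{d_i}$ for each loose $y_i$.

\begin{lem}\label{order}
Let $R$ be large. A configuration of degree at most $\rho^2N$ with a loose letter equals a combination of configurations, of no larger degree, with at most half its weight. Consequently a word of length $k\le cN$ equals a combination of ordered monomials of weight at most $(Ck/N)^{k/2}$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{order}]
Move a loose $y_i$ to the power $y_i^{k_i}$ and absorb it. This multiplies the weight by at most $1/4$. By (S1), the terms created in passing $y_j^{k_j}$ have relative weight at most
$$C\,\frac{k_j}{N}\,R^{-d_j}\Big(\frac N{k_j}\Big)^{1/2}\frac{(4R)^{d_j-1}}{\rho}\le \frac{C'}R .$$
Those created in passing the other loose letters have relative weight at most $\rho^2N\cdot C/(N\rho^2R)$. This proves the first statement. For the second, take $\rho^2=k\max d_i/N$ and iterate.
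\end{proof}

\subsection{Quantum factorials and the double sine function}
Put $\{w\}=2\sin(2\pi w/r)$ and $\Gamma(w)=b^{-1}S_b(bw)$, where $S_b$ is the double sine function and $b^2=2/r$ (see \cite{Ru,LMSWY}). Then $\Gamma(1)=1$ and
\begin{equation}\label{gamma}
\Gamma(w+1)=\{w\}\Gamma(w),\qquad \Gamma(w+\tfrac r2)=2\sin(\pi w)\Gamma(w),\qquad \Gamma(w)\Gamma(1+\tfrac r2-w)=\tfrac r2 .
\end{equation}
There are no zeros or poles in $0<\re w<1+r/2$. Locally uniformly for $0\le\re\theta\le2\pi$ with $\theta\ne0,2\pi$,
\begin{equation}\label{asy}
\Gamma(N\theta)=\Big(\frac{r}{4\sin(\theta/2)}\Big)^{1/2}e^{N\mathcal L(\theta)}\big(1+O(1/N)\big),\qquad \mathcal L(\theta)=\int_\pi^\theta\log\big(2\sin\tfrac s2\big)\,ds.
\end{equation}
By \eqref{gamma} this remains true slightly beyond the strip, off the real axis. If $\mathrm D_2$ is the Bloch--Wigner function, then
\begin{equation}\label{BW}
\re\mathcal L-\im\theta\,\frac{\partial\re\mathcal L}{\partial\im\theta}=-\mathrm D_2(e^{i\theta}).
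\end{equation}
For $m\in\Z$ put $\br m=\Gamma(m')$, where $m'\equiv m$ modulo $r$ and $1\le m'\le r$. Then
\begin{equation}\label{refl}
\br m\br{1-m}=\pm(-1)^{m'}r,
\end{equation}
with a sign independent of $m$.

\section{Computation of the Reshetikhin--Turaev invariants}\label{s3}

The goal of this section is to write each state sum as a sum of one hypergeometric term over colors of both signs.

\subsection{State sums}
Any two pants decompositions are joined by elementary moves \cite{HT}. A move replaces a curve $\gamma$ by a curve $\gamma'$ inside a four-holed sphere or a one-holed torus $F$. We call it a \emph{block}. Let $x,x'$ be the colors of $\gamma,\gamma'$. For a pants decomposition $P$ put
$$\Delta_P=\prod_{\gamma\in P}\gamma^2(\gamma^2-4)\prod_{\text{pants }(a,b,c)}\big((a^2+b^2+c^2-4)^2-a^2b^2c^2\big).$$
It vanishes on the \emph{walls} $\lambda_e^4=1$ and $(\lambda_a\lambda_b^{\pm1}\lambda_c^{\pm1})^2=1$. These cut the real colors into \emph{chambers}. The sign $\doteq$ means equality up to a fixed power of $r$ and a root of unity which, in each chamber, depends only on the colors modulo $4$.

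For quadruples $\alpha,\beta$ with integral differences and $\sum\beta_j-\sum\alpha_i=2$, put
\begin{equation}\label{sphere}
K(\alpha,\beta)=\prod_{i,j=0}^3\br{\beta_j-\alpha_i}^{1/2}\ \sum_z\frac{\prod_i\br{z+\alpha_i}}{\prod_j\br{z+\beta_j}} .
\end{equation}
The kernel $K_F$ of a sphere block is the symmetric $6j$-symbol. By \eqref{refl}, Racah's formula \cite{MV} reads $K_F\doteq K(\alpha,\beta)$ with $\alpha_i=T_i$ and $\beta=(-1,Q_1+1,Q_2+1,Q_3+1)$. Here $T_i$ and $Q_j$ are the usual sums of three and of four of the $j_e$.

For a torus block with boundary color $x_1=j+\frac12$, put $n=2x-j-1$ and $n'=2x'-j-1$. The kernel is a normalized Rogers polynomial \cite{Ki}:
\begin{equation}\label{torus}
K_F=\Big(\frac{\br{n+1}\br{n'+2j+2}}{\br{n'+1}\br{n+2j+2}}\Big)^{1/2}\frac1{\br{j+1}}\sum_{z=0}^n\frac{\br{z+j+1}\br{n-z+j+1}}{\br{z+1}\br{n-z+1}}\,t^{x'(n-2z)} .
\end{equation}

Consider the trace of a power of $\Phi$ times an ordered product $f$ of diagonal elements. Choose a path of pants decompositions which is closed up by that power of $\varphi$ and which contains the curves of these elements in the right order. Lengthen it so that $x$ and $x'$ are distinct from the other colors of their block. The trace is
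\begin{equation}\label{state}
Z(f)=c_r\sum_{j}f(\lambda)\,\epsilon(j)\,t^{Q(x)}\prod_e\{2x_e\}\prod_FK_F .
\end{equation}
Here $\log|c_r|=O(\log r)$, $\epsilon\doteq1$, and $Q=\sum q_ex_e^2$ with $q_e\in\frac14\Z$ accounts for framings. We let $\Delta$ be the product of the $\Delta_P$ along the path.

The invariant of the double $DW$ of an ideally triangulated manifold $W$ has the same form, with $Q=0$ \cite{Ro,DKY}. The blocks are the doubled truncated tetrahedra, the pants are the doubled hexagons, and the curves are the doubled edges. In this case $\Delta$ is the corresponding product over all curves and pants.

\subsection{Symmetry of the state sums}
Let the pants of a sphere block be $(x,x_1,x_2)$, $(x,x_3,x_4)$, $(x',x_1,x_3)$ and $(x',x_2,x_4)$. Put
\begin{equation}\label{AW}
\begin{aligned}
\alpha&=\big(\tfrac12+x_3+x',\ \tfrac12+x_2+x,\ \tfrac12+x_3-x',\ \tfrac12+x_2-x\big),\\
\beta&=\big(1+x_1,\ 1+x_2+x_3+x_4,\ 1-x_1,\ 1+x_2+x_3-x_4\big).
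\end{aligned}
\end{equation}

\begin{pr}\label{sym}
Change the signs of any of the admissible colors $x_e$. Up to $\doteq$, the original kernel is given by \eqref{sphere} with \eqref{AW}, or by \eqref{torus}, evaluated at the signed colors. The sum is over one interval, or is a difference of sums over two. In each chamber the ends of these intervals are the points where the argument of a denominator equals $1$, or the argument of a numerator equals $r$, modulo $r$.
\end{pr}
\begin{proof}[Proof of Proposition \ref{sym}]
Let $\{a\}_k=\{a\}\cdots\{a+k-1\}$. If $0\le n<r$ and $a+b+c+1-n=d+e+f$, Sears' transformation \cite[(III.15)]{GR} says that
$$\sum_{k=0}^n(-1)^k\frac{\{1\}_n}{\{1\}_k\{1\}_{n-k}}\{a\}_k\{b\}_k\{c\}_k\{d+k\}_{n-k}\{e+k\}_{n-k}\{f+k\}_{n-k}$$
is unchanged by $(b,c,e,f)\mapsto(d-b,\,d-c,\,1+a-e-n,\,1+a-f-n)$. This is a polynomial identity, so it holds at our root of unity. Let $\alpha$ and $\beta$ be a common translate of $(-n,a,b,c)$ and $(1,d,e,f)$. The nonzero terms form an interval of the stated kind. Up to $\doteq$, their sum is the sum in \eqref{sphere} times $\prod_j\br{\beta_j-\alpha_0}\prod_{i\ge1}\br{\beta_0-\alpha_i}$. The substitution replaces $w=\beta_j-\alpha_i$ by $1-w$ when exactly one of $i,j$ lies in $\{0,1\}$, and retains the other eight differences. Hence it preserves $K(\alpha,\beta)$.

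The signs of $x,x',x_1,x_4$ only permute the entries of \eqref{AW}. Whatever the signs of $x_2,x_3$, we can therefore arrange that
$$xx_1x_2<0,\quad x'x_1x_3<0,\quad xx_3x_4>0,\quad x'x_2x_4>0,\quad n=\beta_0-\alpha_0-1\ge0.$$
After the substitution, the sixteen differences are the numbers $\frac12\pm|x_a|\pm|x_b|\pm|x_c|$ with an odd number of minus signs. Writing out the four cases gives Racah's quadruples, up to order, translation and the symmetry $(\alpha,\beta,z)\mapsto(1-\beta,1-\alpha,-z)$.

In \eqref{torus}, the sign of $x'$ is changed by $z\mapsto n-z$. The sign of $x$ is changed by $z\mapsto z-n-j-1$ and \eqref{refl}. For $x_1$, use Euler's transformation \cite[(III.3)]{GR} of the ${}_2\phi_1$, in the limit where its parameter tends to $t^{j+1}$. It expresses the sum times $\prod_{|i|\le j}\{2x'+i\}$ as the same series with $(j,n)$ replaced by $(-1-j,n+2j+1)$. The surviving terms are $0\le z\le j$ and their mirror images, with opposite signs. No denominator vanishes, since $n+2j+1<r$. Comparing the terms $z=0$ shows that the prefactors agree.
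\end{proof}

Each pair of pants lies in two blocks, so by \eqref{refl} the square roots in \eqref{state} combine into integral powers. Let $H(x,z)$ be the resulting summand, with one variable $z$ for each block, with $\Gamma$ in place of $\br{\cdot}$, and with \eqref{AW} used for the spheres. We regard $Z(f)$ as the average of the sums over all choices of signs. It then makes sense for every Laurent polynomial $f(\lambda)$, and depends only on the symmetrization of $f$.

We need one more insertion. The kernels satisfy
\begin{equation}\label{rec}
\gamma'K_F(x)=A_+K_F(x+a)+A_0K_F(x)+A_-K_F(x-a),
\end{equation}
with $a=1$ for spheres and $a=\frac12$ for tori. These are the Askey--Wilson difference equation and the Rogers recurrence \cite{GR}. Both follow from termwise identities by telescoping, so they hold with the same coefficients for all the sums in Proposition \ref{sym}. They describe the action of $\gamma'$ in the basis of $\gamma$, since that action has the same eigenvectors and eigenvalues. Thus inserting
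$$\Omega_F=N\gamma'[\gamma,\gamma']\gamma\in\mathcal A$$
in the block $F$ applies a fixed difference operator to its factor of $H$. Let $T$ be the limit of the ratio of that factor at $x+a$ and at $x$. The symbol of the operator is a nonzero constant times
\begin{equation}\label{Omega}
\gamma\gamma'(\lambda-\lambda^{-1})(A_+T-A_-T^{-1}).
\end{equation}
A \emph{probe} is a fixed polynomial in the $\gamma_e^2$, the products $\gamma_a\gamma_b\gamma_c$ over pants, and the $\Omega_F$, of degree at most one in each $\Omega_F$.

\section{From sums to integrals}\label{s4}

In this section we show that a generically weighted state sum grows at the rate of a critical value.

Fix a state sum and a list of slots $(Y_j,\kappa_j)$. Assume that it contains the \emph{auxiliary slots} $(\gamma_e^2-s_e,\tau)$ and $(\gamma_e^{2D},\tau)$ for every color. Here $|s_e|<1$, $\tau>0$, and $D$ exceeds the degrees of the other $Y_j$. Fix $\eta>0$, write $\Delta^{\eta N}$ for $\Delta^{\lfloor\eta N\rfloor}$, and put
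$$\psi=\sum_j\kappa_j|Y_j|^2+\eta\log|\Delta| .$$

\subsection{Potential functions}
Let $\mathbb B$ be the space of complex $\theta$ with $\Delta\ne0$, modulo the vectors with entries in $\pi\Z$ whose sum over each pair of pants lies in $2\pi\Z$. Let $\mathbb Y\to\mathbb B$ have a fiber coordinate $u=t^{z+\beta_0}\in\mathbb P^1$ for each sphere block, and $u=t^z\in\C^*$ for each torus block. Put $\nu=\dim_\C\mathbb Y$. We regard $H$ as the form $H\,dx\,dz$.

Let $\mathsf X^m$ denote the exponentials $e^{2\pi i m\cdot(x,z)}$ whose frequencies lie in $\frac18\Z$ for $x$ and in $\Z$ for $z$. A \emph{section} near a point of $\mathbb Y$ is a sequence of holomorphic forms $\mathsf R H$. Here $\mathsf R$ is a rational function of these exponentials, independent of $r$, whose denominator is a product of factors $1-\zeta\mathsf X^m$ with $\zeta$ a root of unity. By \eqref{gamma} this class is preserved by the periods of $\mathbb Y$. This is where the residue class of $r$ is used.

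The \emph{level} of a section $e$ at a point is $\psi$ plus the infimum, over neighborhoods, of $\limsup N^{-1}\log\sup|e|$. Fix a very negative $t_0$. All sections will have level below a fixed $t_1$, and we work modulo \emph{negligible} sequences, those of level less than $t_0$.

For each block, the ratio $e(z+1)/e(z)$ is the same for all sections. It tends to a rational function $\varrho(u)$, whose zeros and poles do not cancel over $\mathbb B$. There are three kinds of points.

\begin{enumerate}[(A)]
\item \emph{No $u$ is $0$, $\infty$, or a zero or pole of $\varrho$.} Shift all arguments into the strip of \eqref{asy} and expand the denominators. Locally every section is then a finite combination of the \emph{sheets}
$$e_m=e_0\mathsf X^m=r^\sigma e^{NS_m}\big(a_m+O(1/N)\big),\qquad a_m\ne0 .$$
The coefficients of the non-negligible sheets are unique. We call the holomorphic functions $S_m$ potentials.

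\item \emph{A sphere block has $u=0$ or $\infty$.} Near $u=0$, shift the contour in the integral for $\log S_b$. Since $\sum\beta_j-\sum\alpha_i=2$, the quadratic terms leave a factor $u$, which cancels the pole of $dz$. So one sheet equals a function of the colors times $\exp(\sum_{0<k<r/4}c_ku^k)\,du$, with relative error $O(|Cu|^{r/8})$. On a small enough disc the error is negligible, and we admit this holomorphic form as a section across $u=0$. The other sheets are its multiples by the $\mathsf X^m$, and those with a nonzero frequency in $z$ have level $\pm\infty$ at $u=0$. The point $\infty$ is the same.

\item \emph{Some $u$ is a zero or pole of $\varrho$.} By the difference equation, every nearby section continues holomorphically along one of the two real $z$-directions. Its level decreases in that direction as fast as we like. The same holds for negligible combinations of sections.
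\end{enumerate}

Let $\E=\sum\im w\,\partial/\partial\im w$, summed over all the variables $w=x_e,z$. The operator $1-\E$ kills the contributions of $\mathsf X^m$ and of the Gaussian factors. By \eqref{BW}, the level $\ell=\re S_m+\psi$ of every sheet satisfies
\begin{equation}\label{euler}
\ell-\E\ell=\sum_F\mathcal D_F+\psi-\E\psi .
\end{equation}
Here $\mathcal D_F$ is the sum of $-a\,\mathrm D_2(t^w)$ over the factors $\br w^a$ in the term of $K_F$, with the bounded shifts in $w$ omitted. It is bounded. The walls are hyperplanes defined over $\mathbb R$, so $\log|\Delta|-\E\log|\Delta|$ is bounded above and tends to $-\infty$ at the walls. Because of the slots $\gamma_e^{2D}$, the right side of \eqref{euler} therefore tends to $-\infty$ at infinity in $\mathbb B$.

\subsection{The cycle of a state sum}
A \emph{chain} is a finite sum $\sum\omega_i\otimes e_i$. Each $\omega_i$ is a smooth compactly supported form on $\mathbb Y$, independent of $r$, and $e_i$ is a section near its support. A \emph{cycle} is a chain of degree $\nu$ whose differential is negligible. Two cycles are \emph{equivalent} if they differ by a differential and a negligible chain. The \emph{period} of a cycle on $f$ is $c_r\sum\int\omega_i\wedge fe_i$. An insertion $\Omega_F$ acts on $\mathsf RH$ through the factor $H$.

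\begin{lem}\label{cycle}
There is a cycle $\mathcal C$ whose period on $f=h\Delta^{\eta N}Y^k/W(k)$ is $Z(f)+O(e^{N(t_0+1)})$, for every probe $h$ and uniformly in $k$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{cycle}]
Fix the signs, a chamber and the intervals of summation. Let $w_1,\dots,w_\nu$ be integral coordinates on this lattice, and put $X_i=e^{2\pi iw_i}$. The summand is the restriction of a section $e$. Indeed, the poles of $1/\Gamma(w)$ at half-integers between $r/2$ and $r$ are removed by the factor $(1+e^{2\pi iw})/2$. Let $\chi$ be a bump function equal to $1$ near $0$, with very small support, and put $\chi_i=\chi(\im w_i/N)$. By Cauchy's formula, $\omega=\bigwedge d\chi_i/(X_i-1)$ represents summation over the lattice.

Let $w\ge0$ be the inequality at one end of an interval. Just beyond that end, $e$ is divisible by $e^{2\pi iw}-1=\sum g_i(X_i-1)$. Let $\iota$ be the odd derivation which replaces $d\chi_i/(X_i-1)$ by $g_i\chi_i$, so that $d\iota+\iota d=e^{2\pi iw}-1$. Let $\sigma$ be a function of $\re w/N$ which drops from $1$ to $0$ just beyond the end. The operator
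$$\sigma+(e^{2\pi iw}-1)^{-1}\,d\sigma\wedge\iota$$
commutes with $d$. Apply all these operators to $\omega\otimes e$. Then cut off so close to the walls that the differential, and the omitted terms of the sum, are negligible. This is possible because of $\eta\log|\Delta|$. Shrinking the support of $\chi$ and using Stokes' formula shows that the period is the lattice sum, up to the stated error. Now add the finitely many pieces.
\end{proof}

\subsection{Steepest descent}
Let $c$ be the infimum of the numbers $b$ such that $\mathcal C$ is equivalent to a cycle of level less than $b$. It depends only on the residue class of $r$. In our applications $c$ has a lower bound independent of $t_0$, so we assume $c>t_0+2$.

\begin{lem}\label{descent}
Let $a>t_0+1$, and suppose that no sheet has a critical point of its level with value in $[a,b]$. Then every cycle of level less than $b$ is equivalent to one of level less than $a$.
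\end{lem}
\begin{proof}[Proof of Lemma \ref{descent}]
In each chart and for each sheet, we choose a vector field along which the level falls at rate at least $2$, wherever it is close to $[a,b]$. In charts of type (C) we use the real $z$-direction for all sections. Near $u=0,\infty$ we use a multiple of $u\partial_u$, except on the sheets that extend across these points. This also works for torus blocks, where $\varrho(0)$ and $\varrho(\infty)$ are $\lambda'^{-2}\lambda_1^{\pm1}\ne1$. In the remaining cases, outside a compact set $\mathbb B_0\subset\mathbb B$, we use $-\E$ (smoothed at $u=0,\infty$), by \eqref{euler}. Over $\mathbb B_0$ we use a normalized gradient. Over a compact subset of $\mathbb B$ all but finitely many sheets have a large gradient, so the fields are uniformly bounded there.

Take a finite partition of unity $\chi_1,\dots,\chi_s$ over a large compact subset of $\mathbb B$, and a small $\delta>0$. Let the cycle have level less than $b'$. At the $i$th step, expand it in the sheets of the $i$th chart. Transport the coefficient of each sheet for unit time along $\delta\chi_i$ times its field, cut off slightly below the level $a$. These coefficients are closed forms where they are not negligible, so the class of the cycle is unchanged. In a chart of type (C), transport all the forms together.

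Along this motion the function $\ell+\delta(\chi_1+\dots+\chi_{i-1}+\vartheta\chi_i)$, where $\vartheta$ is the time, has derivative at most $\delta\chi_i(-1+C\delta)\le0$. After $s$ steps the level is therefore less than $b'-\delta$. We repeat this until we pass $a$. Outside $\mathbb B_0$, points of the base move only along $-\E$, for a total time $O(b-a)$. That flow contracts imaginary parts and reaches no wall in finite time. So the supports stay over one compact set, and one $\delta$ serves throughout.
\end{proof}

At a critical point $\varrho(u)=1$ in every block. Apart from the roots $0,\infty$ of a sphere block, this is a quadratic equation. Its roots $u_\pm$ are generically distinct and lie in $\C^*$. This stays true when colors are repeated, as one sees at $\theta_e=\pi$ for a sphere block and from the explicit equation in Lemma \ref{Dvol} for a torus block. The ratio $T$ is a nonconstant M\"obius function of $u$. By the telescoping identity behind \eqref{rec}, the values $T(u_\pm)$ are the two solutions of
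\begin{equation}\label{trace}
\gamma'=A_+T+A_0+A_-T^{-1}.
\end{equation}
Hence \eqref{Omega} takes opposite nonzero values at $u_+$ and $u_-$.

\begin{pr}\label{saddle}
For almost every $(s_e)$, there are a finite nonempty set $\mathfrak P$ of critical points of level $c$, at which no $\Omega_F$ vanishes, and numbers $\mathsf M_r=e^{Nc+O(\log N)}$, with the following properties.
\begin{enumerate}[(1)]
\item For every probe $h$, $Z(h\Delta^{\eta N}Y^k)/W(k)=O(\mathsf M_r)$ uniformly in $k$. It is $o(\mathsf M_r)$ if $h$ vanishes on $\mathfrak P$. The exponents of the factors of $\Delta$ may be changed by bounded amounts.
\item There are a probe $h$ and exponents $k=k(r)$ with $|Z(h\Delta^{\eta N}Y^k)|/W(k)\ge C^{-1}\mathsf M_r$ for all large $r$.
\end{enumerate}
\end{pr}
\begin{proof}[Proof of Proposition \ref{saddle}]
The $\gamma_e^2$ are local coordinates on $\mathbb B$. On the variety $\varrho=1$, the remaining critical point equations of a sheet therefore express $(\bar s_e)$ as a real analytic function of the point. By Sard's theorem, for almost every $(s_e)$ all critical points are nondegenerate, and they avoid $u_+=u_-$, $u=0,\infty$ and $Y_j=0$. By \eqref{euler}, only finitely many have level above $t_0$.

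Near each critical point $p$ of level $c$, lower the level of its sheet by a bump of height $2\varepsilon$. For small $\varepsilon$ this creates no new critical point. Apply the proof of Lemma \ref{descent} to the modified levels, using a single chart near $p$. We find that $\mathcal C$ is equivalent to $\sum\omega_p\otimes e_p$ plus a chain of level less than $c-\varepsilon$, with $\omega_p$ supported near $p$. By the Morse lemma, $\omega_p$ represents $n_p$ times the descending disc $D_p$, relative to the lower level set. Here $n_p=0$ unless $p$ has index $\nu$. By the definition of $c$, the set $\mathfrak P=\{p:n_p\ne0\}$ is nonempty. For $f=\Delta^{\eta N}Y^k/W(k)$ we get
$$Z(hf)=c_r\sum_{p\in\mathfrak P}n_p\int_{D_p}\big(h+O(1/N)\big)fe_p+O(e^{N(c-\varepsilon)}).$$
On $D_p$ we have $|f|\le Ce^{N\psi}$, and the level has a nondegenerate maximum at $p$. This gives (1), with $\mathsf M_r=|c_r|r^{\sigma}N^{-\nu/2}e^{Nc}$.

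For (2), fix $p\in\mathfrak P$ and take $k_j=2\kappa_jN|Y_j(p)|^2+O(1)$. Then $|f|$ touches $e^{N\psi}$ at $p$, up to a bounded factor. So $p$ is a nondegenerate saddle point of $fe_p$, and the saddle point formula applies on $D_p$. Laurent polynomials on $\mathbb B$ and the $\Omega_F$ separate the points of $\mathfrak P$. Choose $h$, multilinear in the $\Omega_F$, which vanishes at all of them except $p$. Multiply it by a high power of $\prod\gamma_e^2$. Its symmetrization in $\lambda$ is then a probe, and has the same value of $Z$.
\end{proof}

\section{Geometry of the critical points}\label{s5}

In this section we identify $\mathcal D_F$ with a volume, and estimate sums of these volumes along orbits.

\subsection{Potential functions and volume}
Let $\xi\in X$ be generic and let $P$ be a pants decomposition. A choice of a fixed point at infinity for each curve gives an equivariant pleated surface, with two ideal triangles in each pair of pants. Let $v(P,P';\xi)$ be the signed volume between the surfaces of $P$ and $P'$, averaged over the choices. It is additive along paths. For an elementary move it depends only on the restriction of $\xi$ to $F$, and we call it $v_F$.

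The characters of $F$ form a double cover of the space of traces of $\gamma$, $\gamma'$ and $\partial F$. The deck involution is induced by an orientation-reversing map of $F$, and it changes the signs of $\Omega_F$ and $v_F$. The symbols of the difference operators by which curves act define a Poisson map from the variables $(\lambda,T)$ to the characters of $F$. Rescaling $T$ is therefore the twist flow along $\gamma$. By \eqref{trace} and \eqref{Omega}, the roots $u_\pm$ correspond to the two characters with the given traces, and the values of $\Omega_F$ match.

\begin{lem}\label{Dvol}
For a suitable orientation of $\mathbb H^3$ we have $\mathcal D_F=v_F$ for all blocks. The function $v_F$ is bounded and extends continuously to $X$. It is locally H\"older off the walls.
\end{lem}
\begin{proof}[Proof of Lemma \ref{Dvol}]
Let $S_\pm(\theta)$ be the potential of the block at $u_\pm$. We first show that $\mathcal D_F(u_+)+\mathcal D_F(u_-)=0$. Write $\sim$ for equality up to a signed monomial.

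For a sphere, let $a_i,b_j$ be the monomials given by $\alpha_i,\beta_j$. Then $\prod(1-a_iu)-\prod(1-b_ju)=c'u(u-u_+)(u-u_-)$. Substituting $u=1/a_i$ and $u=1/b_j$ gives
$$c'\prod_\pm(1-a_iu_\pm)\sim\prod_j(1-b_j/a_i),\qquad c'\prod_\pm(1-b_ju_\pm)\sim\prod_i(1-b_j/a_i).$$
For a torus, put $a=\lambda^2/\lambda_1$ and $c_\pm=1-\lambda'^2\lambda_1^{\pm1}$. The equation is $(1-\lambda_1u)(u-a)=\lambda'^2(1-u)(u-\lambda_1a)$. It gives $u_+u_-\sim c_+/c_-$ and
$$c_+\prod_\pm\Big(1-\frac a{u_\pm}\Big)\sim(1-a)(1-\lambda_1),\qquad c_+\prod_\pm\Big(1-\frac{\lambda_1a}{u_\pm}\Big)\sim c_-\prod_\pm(1-\lambda_1u_\pm)\sim(1-\lambda_1^2a)(1-\lambda_1).$$
In the exponential of the gradient of $S_++S_-$, these factors cancel against the prefactor of the kernel. The factor $c'$ drops out because $\sum\beta_j-\sum\alpha_i$ is constant. Only monomials remain, so $(1-\E)\re(S_++S_-)$ is constant. It is odd under complex conjugation, hence zero.

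Now double the block along its pants, and put the two characters on the two halves. We obtain a representation of a manifold with torus boundary, of volume $2v_F$. The meridians have complex lengths $2i\theta_e$. Let $s_e$ be those of the longitudes. The variation formula for volume \cite{NZ,CCGLS} is
$$d(2v_F)=\pm\sum_e\big(\re s_e\,d\re\theta_e+\im\theta_e\,d\im s_e\big).$$
Work near a generic point of the branch locus, on which $v_F$ and the $s_e$ vanish. The formula shows that $\sum s_e\,d\theta_e$ has a primitive $S$ vanishing on the locus, and that $2v_F=\pm(1-\E)\re S$.

The length $s_\gamma$ is the twist relating the two characters. The trace of $\gamma'$ has degree $1$ in $e^{\pm s_\gamma}$ for a sphere, and degree $\frac12$ for a torus. So \eqref{trace} gives $\partial(S_+-S_-)/\partial\theta_\gamma=\pm s_\gamma$ in both cases. The sign is the same for all moves, because the Goldman bracket fixes the direction of the twist. Since $S_+-S_-$ also vanishes on the locus, it equals $\pm S$. Analytic continuation proves $\mathcal D_F=v_F$.

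Finally, $\mathcal D_F$ is continuous in the colors and in $u\in\mathbb P^1$. The unordered pair of its values at $u_\pm$ is continuous in the colors, since the terms involving $u$ cancel where the quadratic vanishes identically. It is zero on the branch locus. Off that locus the double cover is unramified, so the signs extend across the walls. The H\"older property holds for algebraic functions and for $\mathrm D_2$.
\end{proof}

\subsection{A volume gap}
Let $v(\xi)$ be the sum of the $v_F$ along a path from $P_*$ to its image under the monodromy, and put $v_n(\xi)=\sum_{k<n}v(\varphi^k\xi)$. Let $\xi_*\in X$ be the holonomy of the fiber, or its complex conjugate, chosen so that $v(\xi_*)=\vv$. It is a smooth point and lies on no wall. By Kapovich \cite{Kap} it is a hyperbolic fixed point of $\varphi$: the derivative has no eigenvalue of modulus one.

\begin{lem}\label{gap}
There is $C_1$ such that for every neighborhood $U$ of $\xi_*$ there are $\delta>0$ and a neighborhood $U'$ for which:
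\begin{enumerate}[(1)]
\item $v_n(\xi)-n\vv\le C_1-\delta\,\#\{k<n:\varphi^k\xi\notin U\}$ for all $\xi$ and $n$;
\item $v_n(\xi)-n\vv\le-\delta/2$ if $\xi,\varphi^n\xi\in U'$ and the orbit segment between them leaves $U$.
\end{enumerate}
\end{lem}
\begin{proof}[Proof of Lemma \ref{gap}]
By continuity we may assume that $\xi$ is generic. Let $\pi_1\Sigma$ act on one copy of $\mathbb H^3$ by $\xi_*$ and on another by $\xi$. A discrete group acts amenably on the sphere \cite{Zi}, so there is an equivariant measurable map from the first sphere to the probability measures on the second. Let $\mu_p$ be the image of the visual measure at $p$.

These measures have no atoms. Indeed, the mass of each atom is harmonic in $p$. The sum of the squares of the masses is then a bounded subharmonic function on the infinite cyclic cover of $M_1$, which is recurrent. So the masses are constant, and the heaviest atoms would form a finite $\xi$-invariant set.

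Let $f(p)$ be the barycenter of $\mu_p$. Let $a$ and $b$ be the random unit vectors at $p$ and $f(p)$ pointing to corresponding boundary points. Put $G=\mathbb E[b\otimes b]$ and $J=\mathbb E[b\otimes a]$. Differentiating $\mathbb Eb=0$ gives $(1-G)df=2J$, and $JJ^T\le G/3$. Hence, as in \cite{BCG},
\begin{equation}\label{jac}
\operatorname{Jac}f\le\frac{8}{3^{3/2}}\,\frac{\sqrt{\det G}}{\det(1-G)}\le1 .
\end{equation}
The middle term is close to $1$ only if $G$ is close to $1/3$. If $\operatorname{Jac}f(p)$ is close to $1$, then $3J$ is close to a rotation $O$, and $\mathbb E|b-Oa|^2$ is small. So the boundary map, seen from $p$, is close in measure to a M\"obius map. Cut the cyclic cover into fundamental slabs. If $p$ lies in the $k$th slab, it follows that $f$ is close to an isometry on that slab, and that $\varphi^k\xi$ is close to $\xi_*$. Thus $D_k=\int_{\text{slab }k}(1-\operatorname{Jac}f)$ is nonnegative, and $D_k\ge\delta$ when $\varphi^k\xi\notin U$.

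By Stokes' formula,
$$v(\varphi^k\xi)-\vv=-D_k+\beta_{k+1}-\beta_k,$$
where $\beta_k$ is the volume between the image of the $k$th fiber and its pleated surface. We claim that $\beta_k$ is bounded. Fix a triangulation of the fiber, and map its vertices equivariantly. Let $\mu'_p$ be the average of the visual measures of their images, with weights proportional to the squares of the barycentric coordinates of $p$. The barycenters of the $\mu'_p$ form a straight triangulated surface. A bounded number of geodesic simplices lie between it and the pleated surface. The family $\mu_p\cos^2s+\mu'_p\sin^2s$ has logarithmic derivatives bounded in $L^2$. By the proof of \eqref{jac}, its barycenters give a homotopy of bounded Jacobian. This proves the claim, and hence (1).

When $D_k$ is small, $\beta_k$ is close to its value at $\xi_*$, which does not depend on $k$. For (2), extend the segment by $L$ steps at each end. If $U'$ is small, this changes all partial sums very little. If each extension contains a slab with small $D_k$, apply the formula between these two slabs. Otherwise $\sum D_k\ge cL$, and for large $L$ this exceeds the boundary terms by more than $\delta$.
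\end{proof}

\subsection{Perturbed orbits}
From now on $y_i=b_i-b_i(\xi_*)$. Consider the slots $(y_i,R^{-2d_i})$. If $b_i$ has components $\gamma_1,\dots,\gamma_s$, add the \emph{companions} $((\gamma_j^2-\gamma_j^2(\xi_*))^s,R^{-2d_i})$. They ensure that the sum of $\kappa(1-\E)|Y|^2$ over these slots is at most $CR^{-2}$ everywhere. Fix a loop of pants decompositions, based at $P_*$, which passes through these slots in order.

The \emph{twist} of a slot $(Y,\kappa)$ moves a point of $X$ along $\mathsf H_Y$ for the complex time $2\kappa\overline Y$. It is invertible, since it preserves $Y$. A \emph{round} consists of $n_0$ copies of the path of $\varphi$, followed by the loop with its twists. Let $\Psi_R:X\to X$ be the resulting map. Let $u_R(\xi)$ be the sum of all the terms $v_F$ and $\kappa(1-\E)|Y|^2$ met in a round that starts at $\xi$, minus $n_0\vv$.

\begin{pr}\label{orbits}
For suitable $n_0$ and all large $R$, the sums $\sum_{l<m}u_R(\Psi_R^l\xi)$ are bounded above, uniformly in $m$ and $\xi$.
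\end{pr}
\begin{proof}[Proof of Proposition \ref{orbits}]
We have $u_R\le v_{n_0}-n_0\vv+C$, with $C$ independent of $n_0$ and $R$. By Lemma \ref{gap}(1), we can choose $n_0$ and a compact set $\mathcal K$ outside which $u_R\le-2C_1-3$. As $R\to\infty$, $\Psi_R\to\varphi^{n_0}$ and $u_R\to v_{n_0}-n_0\vv$ locally uniformly. Near $\xi_*$ the maps converge in $C^1$ and fix $\xi_*$. The functions $u_R$ are uniformly H\"older there and vanish at $\xi_*$.

By hyperbolicity there is a neighborhood $U$ in which every orbit segment approaches $\xi_*$ exponentially fast from its two ends. Take $\delta<1$ and $U'$ from Lemma \ref{gap}, for a slightly smaller neighborhood. Shrink $U'$ so that the sum over any segment in $U$ with both ends in $U'$ is at most $\delta/4$.

Fix $L$. For large $R$, the segments of length at most $2L$ in $\mathcal K$, and their sums, are as close as we like to unperturbed ones. Cut an arbitrary segment of length $l\le2L$ at its exits from $\mathcal K$. Its sum is at most $-1$ if there is an exit. It is at most $C_1+1-\delta'l$ if the segment avoids $U'$, where $\delta'>0$ depends only on $U'$. Choose $L$ with $C_1+1-\delta'L\le-1-\sup u_R$.

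Consider a segment between consecutive visits to $U'$ which leaves $U$. If it is short and stays in $\mathcal K$, its sum is at most $-\delta/4$ by Lemma \ref{gap}(2). Otherwise its sum is at most $-1$, as we see by cutting it into pieces of length between $L$ and $2L$ if necessary. These segments pay for the stays in $U$ between them. The two end segments avoid $U'$, and their sums are bounded above.
\end{proof}

\section{Asymptotics of the Reshetikhin--Turaev invariants}\label{s6}

We first estimate norms, from below in Section \ref{s61} and from above in Section \ref{s62}. We pass to traces in Section \ref{s63}, and prove the theorems in Section \ref{s64}.

\subsection{A lower bound for the norms}\label{s61}
\begin{pr}\label{lower}
There is $C$ such that, for every $n$ and all large $r$, $\|\Phi^n\|\ge e^{N(n\vv-C)}$.
\end{pr}
\begin{proof}[Proof of Proposition \ref{lower}]
Remove from $M_n$ a fixed essential simple curve in one fiber. The complement $W$ is hyperbolic, and $\vol(W)>n\vv$. It has a geodesic ideal triangulation in which some tetrahedra may be flat \cite{EP,PP}. Replace each dihedral angle $a$ by $(1-\tau)a+\tau^2$. The new angles $a_F$ belong to truncated hyperideal tetrahedra $\mathcal T_F$ \cite{LY}. They add up to $2\pi+O(\tau)$ around each edge, and $\sum\vol(\mathcal T_F)>n\vv$ for small $\tau$. We apply Section \ref{s4} to $DW$, with the auxiliary slots only.

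\emph{Convexity.} Let $\theta=\pi+i\mathbf l$. Fix $\re z$ so that the real parts of the $(z+\alpha_i)/N$ lie in $(\pi,2\pi)$ and those of the $(z+\beta_j)/N$ lie in $(0,\pi)$, modulo $2\pi$. Take the potential of the block given by \eqref{asy}. Since $\mathcal L''(\theta)=\frac12\cot\frac\theta2$, its real part is a convex function of $(\mathbf l,\im z)$. It grows linearly in $|\im z|$. The prefactors contribute nothing.

Let $\mathbf l$ be the edge lengths of a hyperideal tetrahedron $\mathcal T$. Doubling $\mathcal T$ along its triangles gives a character of the block, with $|v_F|=2\vol(\mathcal T)\ne0$. So the real quadratic has non-real roots, and exactly one lies in our strip. Let $G(\mathbf l)$ be the real part of its critical value. By Lemma \ref{Dvol}, $G-\mathbf l\cdot\nabla G=2\vol(\mathcal T)$. The sign is determined at $\mathbf l=0$, where $G=8\mathrm D_2(i)$. By Schl\"afli's formula the covolume $2\vol(\mathcal T)+a\cdot\mathbf l$ satisfies the same equation, and its gradient is the angle vector $a$. Both functions have zero gradient at $0$, so they are equal. Now fix $\re z$ at the critical point of $\mathcal T_F$. By convexity, the real part of the potential is at least $2\vol(\mathcal T_F)+a_F\cdot\mathbf l$ for \emph{all} real $\mathbf l$ and $\im z$.

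Let $e$ be the sheet given by the product of these potentials and $\prod e^{2\pi ix_e}$. On the plane $\Pi$ with these real parts, its level is at least
$$2\sum\vol(\mathcal T_F)-O(\tau)|\mathbf l|+\psi .$$
Move $\Pi$ by a very small generic real vector, so that it misses the walls. This costs a small multiple of $1+|\mathbf l|$, uniformly in $\im z$ because the term is balanced. For small $\tau$, and then small $\eta$, the level of $e$ on $\Pi$ exceeds $2n\vv$.

\emph{Linking.} For a cycle, integrate the coefficient of $e$ over $\Pi$. That coefficient has compact support there, since the level of $e$ tends to $+\infty$. So the integral depends only on the equivalence class, and it vanishes on cycles of level less than $2n\vv$. We show that it does not vanish on $\mathcal C$.

By the construction in Lemma \ref{cycle}, the integral is, up to a nonzero constant, the sum of the mean values of (summand)$/e$ over the lattice cosets that pass the real point of $\Pi$. Only colors $|x_e|\approx r/4$ occur, because the translates of this point by sign changes are not admissible. For these colors all the terms of Racah's sum have the same sign. So each $6j$-symbol grows at a rate close to $8\mathrm D_2(i)$, and the summand of \eqref{state} has the sign of $\prod\{2|x_e|\}$, up to a constant \cite{Co}.

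On the other hand, we can apply Laplace's method to the sums of Proposition \ref{sym}. Their largest terms lie in our strip. The leading coefficient is a positive multiple of the mean value in $z$, summed over the cosets. If it were zero, Poisson summation would lower the growth rate by a definite amount. So it is nonzero, and it has the sign just found. Finally, the negative color $-|x_e|$ is represented near $r/4$ by $r/2-|x_e|$. Passing to it changes the signs of both $\{2x_e\}$ and $e^{2\pi ix_e}$. Hence all cosets contribute with the same sign, and $c\ge2n\vv$.

\emph{Conclusion.} The manifold $DW$ is obtained by gluing a cobordism that does not depend on $n$, by $\varphi^n$ and its mirror image. Probes and slots are links in this cobordism. By Proposition \ref{saddle}(2) and Lemma \ref{apriori},
$$e^{2Nn\vv-o(N)}\le\|\Phi^n\|^2e^{N(C+C_n(\tau+\eta))},$$
with $C$ independent of $n$. Take $\tau$ and $\eta$ small.
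\end{proof}

\subsection{Localization at the holonomy}\label{s62}
Fix $n_0$ and $R$ as in Proposition \ref{orbits} and Lemma \ref{order}, and put $B=e^{-Nn_0\vv}\Phi^{n_0}$.

\begin{pr}\label{upper}
There is $C$ such that, for every $m$ and all large $r$, all multi-indices $k_1,\dots,k_m$ satisfy
$$\|By^{k_1}\cdots By^{k_m}\|\le e^{CN}W(k_1)\cdots W(k_m).$$
\end{pr}
\begin{proof}[Proof of Proposition \ref{upper}]
Consider the trace $Z(k)$ of $m$ rounds, with their slots, closed up by a \emph{seam}. The seam does not depend on $m$, apart from the choice of the $s'_i$ below. It consists of the following slots.
\begin{enumerate}[(a)]
\item Slots with $\kappa=1$, placed on both sides of (b), whose ordered monomials express every matrix unit with weight $e^{O(N)}$.
\item The slot $(\Delta_{P_*},\kappa_*)$, with $\kappa_*$ large.
\item The slots $(y_i,R'^{-2d_i})$, with $R'$ large.
\item Two groups of slots $(b_i-s'_i,\kappa')$, with $\kappa'$ small and independent parameters $|s'_i|<1$.
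\end{enumerate}
The slots (a) exist. The projector $\pi_a$ onto $e_a$ is a polynomial in the $\gamma_e^2$, of degree $O(N)$ and with coefficients $e^{O(N)}$. By (S3), each matrix unit is an $e^{O(N)}$ multiple of $\pi_a\mathsf m\pi_0\mathsf m'\pi_{a'}$, where $\mathsf m,\mathsf m'$ are ordered monomials in finitely many fixed multicurves.

Add the auxiliary slots. For each $P$ on the path add also a \emph{barrier} $\Delta_P^k$, with $0\le k\le\eta N$ and weight $e^{-Lk}$. We always take $\tau$ and $\eta e^L$ sufficiently small. Put $\mathsf M=\max_k|Z(k)|/W(k)$. Let $\mathsf M'$ be the maximal ratio of norm to weight for the product outside the seam. It suffices to prove that $\mathsf M'\le e^{N(mn_0\vv+C)}$.

Some eigenvalue of $\Delta_{P_*}$ is bounded away from $0$, so (a) gives $\mathsf M\ge e^{N(c'\kappa_*-C)}\mathsf M'$ with $c'>0$. Lemma \ref{apriori} bounds $|Z(k)|/W(k)$ by $e^{CN}\mathsf M'\prod C^{k_j}/W(k_j)$, where the product is over (a)--(d). Fix $\kappa_*$ large. At a maximizer the exponents in the seam are then at most $CN$, and the exponent of (b) is at least $N$. These constants are independent of $m,\tau,\eta,L$. Similarly all exponents are at most $KN/2$, where $K$ may depend on $m$.

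\emph{Step 1: insertions are bounded.} Restrict the exponents outside (c) to $k_j\le KN$. Allow loose letters between the slots, and anywhere in (c). In (c) give them the weights of Lemma \ref{order}, with $R'$ and $\rho=1$. We have
$$\binom klN^{-l}\frac{W(k-l)}{W(k)}\le\frac{\epsilon^l}{l!},$$
where $\epsilon=(2e\kappa K)^{1/2}$ for a slot and $\epsilon=\eta e^L$ for a barrier. By \eqref{comm}, we can choose the weights at the other positions successively, so that moving a letter one position toward (c) halves the weight. They are independent of $\tau,\eta,L$.

If all loose letters lie in (c) and the degree there is at most $N$, Lemma \ref{order} lowers the weight by a definite factor. The auxiliary slots and barriers inside (c) only add terms of small relative weight. If the degree exceeds $N$, Lemma \ref{apriori} bounds the ratio of trace to weight by $e^{CN}(C/R')^N\mathsf M$. This is at most $e^{-N}\mathsf M$ for large $R'$. The supremum of this ratio over all configurations is finite. It is therefore $\mathsf M$.

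\emph{Step 2: maximizers give closed orbits.} Let $k=k(r)$ be a maximizer. Pass to a subsequence on which $k_j/N\to\vartheta_j$, and on which $\mu(h)=\lim Z(k;h)/Z(k)$ exists for all fixed insertions $h$ of words. Commutators are $O(1/N)$. So $\mu$ is a functional on the coordinate ring of a product of copies of $X$, one for each position.

When $\vartheta_j>0$, we may also insert negative powers of $Y_j$. By Step 1, $\mu$ is bounded for the weighted $\ell^1$ norm in which the letters have the above weights and $Y_j^{\pm1}$ has weight $(\vartheta_j/2\kappa_j)^{\pm1/2}$. For a barrier, $\Delta_P$ has weight $e^{-L}$ if $\eta N-k_j\to\infty$, and $\Delta_P^{-1}$ has weight $e^L$ if $k_j\to\infty$. The elements $h$ with $\mu(h\,\cdot)=0$ form a proper closed ideal in this commutative Banach algebra. It contains the limits of the relations \eqref{comm} and of the cyclic symmetry of the trace.

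A character killing this ideal is a family $\xi$ of points of $X$, one for each position, with these properties. It is bounded independently of $\tau,\eta,L$. It closes up under $\varphi^{mn_0}$. Consecutive points differ by the twist of the slot between them, and $2\kappa_j|Y_j|^2=\vartheta_j$. At a barrier they differ by a flow for time at most $\eta e^L$, and $|\Delta_P|\le e^{-L}$ if $\eta N-k_j\to\infty$.

\emph{Step 3: the orbits avoid the walls.} Let $X^\circ\subset X$ consist of the irreducible characters that are fixed by no nontrivial sign change. It is smooth, symplectic and invariant under twists, and $\Delta_{P_*}$ vanishes outside it. The points at (c) and the twist times in the seam are bounded independently of $m$. At (b), $|\Delta_{P_*}|$ is bounded below. So the points in the seam lie in a fixed compact subset of $X^\circ$.

The fields $\mathsf H_{b_i}$ span the tangent spaces of $X^\circ$. For small $\kappa'$, each group (d) therefore moves these points submersively in its parameters. Suppress the auxiliary slots and barriers for a moment. The pairs consisting of a closed orbit and a parameter $s'$ form a manifold of the dimension of the parameter space. The point at any given position is a submersion from it to $X^\circ$. So for almost every $s'$ no closed orbit in our compact set meets a wall. Fix such an $s'$. By compactness there is $L$ such that, for small $\tau$ and $\eta$, all the families of Step 2 have $|\Delta_P|>e^{-L}$ at every barrier. Hence every barrier exponent of a maximizer is $\eta N-O(1)$.

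\emph{Step 4: comparison with the saddle points.} Choose $(s_e)$ generic. By Steps 1 and 3 and Proposition \ref{saddle}, $\mathsf M$ is comparable with $\mathsf M_r$ divided by the weights of the barriers. Let $h$ be a probe vanishing on $\mathfrak P$. Then $\mu(h\,\cdot)=0$. Indeed, rewrite any further insertion as in Step 1, carrying $h$ along. Passing $h$ creates errors $O(1/N)$. The terms that lower a barrier exponent by more than $l$ have total weight tending to $0$ as $l\to\infty$. The other terms tend to zero by Proposition \ref{saddle}(1).

So $\xi$ kills all such probes. Let $h_0$ be a probe without $\Omega$'s which is nonzero at $\xi$, and which vanishes at the points of $\mathfrak P$ whose trace invariants differ from those of $\xi$. Such an $h_0$ cannot vanish on all of $\mathfrak P$. At the remaining points $\Omega_F=\pm\Omega_F(\xi)\ne0$. The probe $h_0\prod(\Omega_F+\Omega_F(\xi))$ then shows that some $p\in\mathfrak P$ has the same character as $\xi$ on every block. By \eqref{euler} and Lemma \ref{Dvol},
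$$c=\sum_Fv_F(\xi)+(\psi-\E\psi)(p).$$
The seam contributes at most a constant independent of $m$. The auxiliary slots and barriers contribute at most $O(\tau+\eta)$. As $\tau,\eta\to0$, the rounds approach an orbit of $\Psi_R$. Since $v_F$ is continuous, Proposition \ref{orbits} gives $c\le mn_0\vv+C$. This proves the proposition.
\end{proof}

We remove the constant by changing the norm, following Rota and Strang \cite{RS}. Proposition \ref{upper} holds for all $m\le m(r)$, if $m(r)\to\infty$ slowly. So there is $\epsilon_r\to0$ such that every product $U$ of $m$ factors $By^k/W(k)$ has norm at most $e^{N(C+m\epsilon_r)}$. Define $\|a\|_*=\sup e^{-Nm\epsilon_r}\|Ua\|$, over all such products, including the empty one. This norm is within a factor $e^{CN}$ of the old one. By Lemma \ref{order},
\begin{equation}\label{loc}
\|Bw\|_*\le e^{o(N)}(Ck/N)^{k/2}\qquad\text{for every word $w$ of length }k\le cN .
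\end{equation}
Proposition \ref{lower} gives $\|B^l\|_*^m\ge e^{-CN}$ for every $m$. Hence
\begin{equation}\label{big}
\|B^l\|_*\ge e^{-o(N)}\qquad\text{for every } l.
\end{equation}

\subsection{From norms to traces}\label{s63}
The next lemma removes insertions from a trace.

\begin{lem}\label{remove}
For $m\ge1$ and every small $\rho>0$ there are $\varepsilon,\delta>0$ such that all words $w$ of length $k\le\varepsilon N$ satisfy
$$|\tr(B^mw)|\le\rho^k\max\big(|\tr B^m|,e^{-\delta N}\big).$$
\end{lem}
\begin{proof}[Proof of Lemma \ref{remove}]
Let $a_k$ be the maximum of the left side over words of length $k$. Put $y'_j=B^{-m}y_jB^m$, so that $\tr(B^mwy_j)=\tr(B^my_j'w)$. The derivative of $\varphi^m$ at $\xi_*$ has no eigenvalue $1$. So each $y_i$ is a combination of the $y_j-y_j'$, of words of length at least two, and of words with coefficients $O(1/N)$. Commuting $y'_j$ through $w$, we get, for some $D$,
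$$a_{k+1}\le C\max_{2\le i\le D}a_{k+i}+C\,\frac{k+1}N\max_{-1\le i\le D}a_{k+i}.$$
Let $\rho$ and $\varepsilon/\rho^2$ be small. Then the maximum of $a_k\rho^{-k}$ over $k\le\varepsilon N+D$ is attained at $k=0$ or at some $k\ge\varepsilon N$. In the second case it is exponentially small by \eqref{loc}.
\end{proof}

Next we construct Weyl operators at $\xi_*$. Let $\mathfrak F_\rho$ be the $\ell^1$ completion of the free algebra on the $y_i$, with each letter of norm $\rho$. For $f\in\mathfrak F_\rho$, let $\cut f$ be the operator given by its terms of length at most $\varepsilon N$, where $\varepsilon/\rho^2$ is small. By \eqref{loc} and \eqref{weight},
\begin{equation}\label{ban}
\|B\cut f\|_*\le e^{o(N)}\sup_{\rho'\le\rho}\|f\|_{\rho'}\,e^{-N\rho'^2/C}.
\end{equation}
For $\varepsilon N/2\le k\le D\varepsilon N$, with $D$ fixed, the right side of \eqref{loc} is at most $e^{o(N)}(\rho/2)^k$. So the following rules hold, with errors at most $e^{o(N)}2^{-\varepsilon N}$ times the norms of $f$ and $g$:
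\begin{equation}\label{rules}
B\cut f\cut g\approx B\cut{fg},\qquad B\cut{f\mathsf rg}\approx0,\qquad B\,\Phi^{l}\cut f\Phi^{-l}\approx B\cut{\varphi^l f}.
\end{equation}
Here $\mathsf r$ is one of finitely many fixed relations of $\mathcal A$. In the last rule $l$ is fixed, and $\varphi^lf$ is obtained by substitution. It lies in an algebra of smaller radius, and $\varepsilon$ must be small for that radius too.

\begin{lem}\label{weyl}
There are $n$, numbers $\varepsilon_1,\delta>0$, and bounded sequences $a_i,a_i^\dagger\in\mathfrak F_\rho$ $(1\le i\le d)$ with the following properties. For $z,z'\in\C^d$ of norm at most $4\varepsilon_1$, put
$$\mathsf w(z,z')=\cut{\exp N(z\cdot a^\dagger-z'\cdot a)},\qquad \mathsf w(z)=\mathsf w(z,\bar z).$$
Then
\begin{align}
B\mathsf w(z)\mathsf w(z')&=e^{iN\im(z\cdot\bar z')}B\mathsf w(z+z')+O(e^{-\delta N}),\label{w1}\\
\|B^n\mathsf w(z,z')B^n\|_*&\le e^{o(N)-N\re(z\cdot z')/2+N(|z|^2+|z'|^2)/8}+e^{-\delta N}.\label{w2}
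\end{align}
\end{lem}
\begin{proof}[Proof of Lemma \ref{weyl}]
We compute in $\mathfrak F_\rho$, for small $\rho$, modulo sums $\sum f_i\mathsf r_ig_i$ with $\sum\|f_i\|\|g_i\|\le N^C$. Holomorphic functional calculus respects such congruences, because resolvents do. For the curves of $P_*$ we thus obtain commuting elements $\lambda_e^2$, as functions of $\gamma_e^2$.

Let $b$ be a multicurve with intersection numbers $I_e$. By (S2), left multiplication by $\gamma_e^2$ satisfies on $b$ a polynomial whose roots are the right multiplications by $(t^a\lambda_e+t^{-a}\lambda_e^{-1})^2$, with $a\in\frac12\Z$ and $|a|\le I_e/2$. These roots differ by $N^{-1}$ times units, since $\lambda_e^4\ne1$ at $\xi_*$. Lagrange interpolation in $N[\gamma_e^2,\cdot\,]$ therefore splits $b$ into bounded components $b_a$, with $\lambda_e^2b_a=t^{2a_e}b_a\lambda_e^2$.

Take linearly independent $a^1,\dots,a^d$ as in (S3), and let $E_j$ be the component of $m_{a^j}$ of weight $a^j$. By (S3), the $E_j$ commute up to powers of $A$. The value $E_j(\xi_*)$ is an extreme coefficient of a trace in the twist variables. It is a product of determinants between eigenvectors of distinct boundary curves of pants, and so it is nonzero. Thus $\log\lambda_e^2$ and $\log E_j$ are defined. Their commutators are $N^{-1}$ times a constant nondegenerate matrix, so their differentials form a basis at $\xi_*$.

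The stable and unstable subspaces of $\varphi$ at $\xi_*$ are Lagrangian. After subtracting constants and making a linear change, we get $a_i,a_i^\dagger$ without constant terms, with $[a_i,a_j^\dagger]=\delta_{ij}/N$ and the other commutators zero. We arrange that $\varphi$ contracts the $da_i^\dagger$ and $\varphi^{-1}$ contracts the $da_i$. By Duhamel's formula, the Weyl relations hold modulo sums of relations of size $e^{C\varepsilon_1N}$. For $\varepsilon_1$ small compared with $\varepsilon$, \eqref{rules} gives \eqref{w1}. It also lets us replace $\mathsf w(z,z')$ by
$$e^{-Nz\cdot z'/2}\,\cut{e^{Nz\cdot a^\dagger}}\,\cut{e^{-Nz'\cdot a}}.$$
Move the first exponential to the left across $B^{n-1}$, and the second to the right across $B^n$. Given $\epsilon>0$, take $n$ large. Modulo relations, the transformed $a_i^\dagger$ and $a_i$ then have norm at most $\epsilon\rho'+O(1/N)$ for all small $\rho'$. Now \eqref{ban} gives \eqref{w2}. We choose $n$ first, then $\varepsilon$, then $\varepsilon_1$.
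\end{proof}

\begin{pr}\label{subseq}
There is $m\ge1$ such that every odd residue class modulo $64$ contains a sequence of levels along which $|\tr B^m|\ge e^{-o(N)}$.
\end{pr}
\begin{proof}[Proof of Proposition \ref{subseq}]
Replace $\|\cdot\|_*$ by a Hilbert norm within a factor $r^d$ of it, and let $\approx$ mean equality up to exponentially small errors. Let $\pi(z)$ be the Weyl operators on the Fock space, which satisfy \eqref{w1} exactly, and put $|\zeta\rangle=\pi(\zeta)|0\rangle$. We have
$$|\zeta\rangle\langle\zeta'|=\int g_{\zeta\zeta'}(z)\pi(z)\,dz,\qquad |g_{\zeta\zeta'}(z)|=(N/\pi)^de^{-N|z-\zeta+\zeta'|^2/2}.$$
Put
$$O_{\zeta\zeta'}=\int_{|z|\le\varepsilon_1}g_{\zeta\zeta'}(z)\mathsf w(z)\,dz,\qquad \chi_{\zeta\zeta'}=B^nO_{\zeta\zeta'}B^n.$$
By \eqref{w2}, $\|\chi_{\zeta\zeta'}\|\le e^{o(N)}$. For points in the ball $\mathcal B$ of radius $\varepsilon_1/8$, the Gaussian tails are exponentially small. So \eqref{w1} gives
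\begin{equation}\label{gram}
(B^nO_{\zeta q})(O_{q'\zeta'}B^n)\approx\langle q|q'\rangle\,\chi_{\zeta\zeta'} .
\end{equation}

\emph{The rank is bounded.} Let $q,q'$ run through a lattice in $\mathcal B$ whose spacing is a large multiple of $N^{-1/2}$. It has at least $c'N^d$ points, and its Gram matrix is within $1/2$ of the identity. Take any $\zeta_1,\dots,\zeta_l\in\mathcal B$. By \eqref{gram}, the tensor product of the Gram matrix with the block matrix $(\chi_{\zeta_i\zeta_j})$ is exponentially close to a matrix that factors through $\mathcal H_r$. But $\dim\mathcal H_r\le r^d$. Comparing singular values, we see that $(\chi_{\zeta_i\zeta_j})$ is exponentially close to a matrix of rank at most $R_0=\lceil(4\pi)^d/c'\rceil$. This bound is independent of $l$. Hence
$$\chi_{\zeta_i\zeta_j}\approx U_iV_j,\qquad V_j:\mathcal H_r\to\C^{R_0},\quad U_i:\C^{R_0}\to\mathcal H_r,$$
where all these maps have norm at most $e^{o(N)}$.

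\emph{Long products are not small.} As a function of $\zeta\in\C^d$, $\chi_{\zeta\zeta}$ is a Fourier transform of $B^n\mathsf w(z)B^ne^{-N|z|^2/2}$ on the ball $|z|\le\varepsilon_1$. Shifting the contour and using \eqref{w2} shows that it is exponentially small, uniformly for $\zeta\notin\mathcal B$. By Cauchy's estimates, the integrand is Lipschitz at $0$ with constant $e^{o(N)}$. Average it against a Gaussian of width $e^{-\epsilon N}$, for small $\epsilon$. We get
$$B^{2n}\approx\int_{\mathcal B}\chi_{\zeta\zeta}\,g(\zeta)\,d\zeta,\qquad \int|g|\le e^{2d\epsilon N+o(N)} .$$
Raise this to the power $l$, use \eqref{big}, and let $\epsilon\to0$. There are $\zeta_i\in\mathcal B$, depending on $r$, with $\|\chi_{\zeta_1\zeta_1}\cdots\chi_{\zeta_l\zeta_l}\|\ge e^{-o(N)}$. So the matrices $G_i=V_iU_{i+1}$ satisfy $\|G_1\cdots G_{l-1}\|\ge e^{-o(N)}$.

\emph{Some trace is not small.} Do this at the $32$ levels $r,r+2,\dots,r+62$, with a common $R_0$ and $l=R_0^{32}+1$. Let $\widehat G_i$ be the tensor product of the $32$ matrices $G_i$. If all words in a family of $s\times s$ matrices have trace zero, then all products of length $s$ vanish (Levitzki's theorem, see \cite{RR}). By the Nullstellensatz, a power of each entry of $\widehat G_1\cdots\widehat G_{l-1}$ is a polynomial combination of finitely many traces of words. After passing to a subsequence, one fixed word therefore has trace at least $e^{-o(N)}$ in modulus. This trace is a product of $32$ traces, each at most $e^{o(N)}$. So each of them is at least $e^{-o(N)}$.

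Let $s$ be the length of this word, and put $m=2ns$. At each of the $32$ levels, its trace is exponentially close to the trace of a product of $s$ operators $\chi_{\zeta\zeta'}$. Hence there are $z_1,\dots,z_s$ with
$$\Big|\tr\prod_{i=1}^sB^n\mathsf w(z_i)B^n\Big|\ge e^{-o(N)} .$$
By \eqref{w2}, $z_i\to0$. The exponentials then have norm $e^{o(N)}$, so \eqref{rules} applies to them with any smaller $\varepsilon$. Thus the product is $\approx B^m\cut f$, with $\|f\|_\rho\le e^{o(N)}$ and with $\rho,\varepsilon$ as in Lemma \ref{remove}. That lemma gives $|\tr B^m|\ge e^{-o(N)}$.
\end{proof}

\subsection{Proof of Theorem \ref{cyclic} and Theorem \ref{main}}\label{s64}

\begin{proof}[Proof of Theorem \ref{cyclic}]
Take $m$ from Proposition \ref{subseq}, and put $n=mn_0$. By \eqref{loc}, $|\tr B^m|\le e^{o(N)}$. We must extend the lower bound from a subsequence to its whole residue class. Apply Section \ref{s4} to $\tr\Phi^n$, with the auxiliary slots only, and with $\eta$ small compared with $\tau$.

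For each $P$ on the path, let $g_P$ be the Taylor polynomial of degree $\lfloor\eta N\rfloor$ of $\Delta_P^{-\eta N}$, in the variable $\Delta_P$ at the point $\Delta_P(\xi_*)\ne0$. The element $\prod_P g_P\Delta_P^{\eta N}-1$ has length at most $C\eta N$, and its norm in $\mathfrak F_\rho$ is at most $(C\rho)^{\eta N}$. By \eqref{loc}, its product with $B^m$ has exponentially small trace. On the other hand, $\prod g_P$ is a combination of monomials in the auxiliary slots, of weight at most $e^{C\eta N}$. Apply Lemma \ref{cycle} along the subsequence of Proposition \ref{subseq}. We obtain $c\ge n\vv-C\eta$.

The number $c$ depends only on the residue class. By Proposition \ref{saddle}(2), for all large $r$ in the class there is $k$ with
$$|Z(h\Delta^{\eta N}Y^k)|/W(k)\ge e^{N(n\vv-C\eta)-o(N)} .$$
By Lemma \ref{apriori}, $|k|/N$ is as small as we like when $\tau$ is small. So Lemma \ref{remove} applies to the insertion. It bounds the left side by
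$$C^{|k|+\eta N+1}W(k)^{-1}e^{Nn\vv}\max\big(|\tr B^m|,e^{-\delta N}\big)\le e^{Nn\vv+C'(\tau+\eta)N}\max\big(|\tr B^m|,e^{-\delta N}\big).$$
Here $\delta$ and the constants do not depend on $\tau$ and $\eta$. Letting these tend to zero, we get $|\tr B^m|\ge e^{-o(N)}$ on the whole class. Hence $N^{-1}\log|\tr\Phi^n|\to n\vv$ along all odd $r$. By \eqref{tv}, this is the required limit for $M_n$. Applying the result to arbitrarily high powers of $\varphi$ gives infinitely many $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Ag}, the manifold has an oriented finite cover that fibers over the circle. The cover is hyperbolic, so its monodromy is pseudo-Anosov. Apply Theorem \ref{cyclic}.
\end{proof}

\section{Further discussion}\label{s7}

We have not proved Conjecture \ref{CY} for $M_1$ itself, and we have no explicit bound for the degree of the cover. We also treat only the modulus of the Reshetikhin--Turaev invariant. The Chern--Simons phase and the torsion factor are not identified.

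The essential use of the cover is in Proposition \ref{subseq}. There the monodromy acts on a multiplicity space of dimension at most $R_0$, and we know only that this action is not nilpotent. A positive answer to the following question should give the conjecture for every closed hyperbolic surface bundle.

\begin{qu}
Can one take $R_0=1$ in the proof of Proposition \ref{subseq}?
\end{qu}

Sections \ref{s3} and \ref{s4} do not use a fibration. It enters through the operator norm in Proposition \ref{upper}, which keeps the dominant saddle points in a compact set. A substitute for this compactness is the first thing needed for manifolds that do not fiber.

\end{document}
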